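\documentclass[reqno]{amsart}
\usepackage{geometry,mathtools,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\crc}{{\mathbb{S}^1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fish}{\mathcal{F}}

\newtheorem{manualtheoreminner}{Theorem}
\newenvironment{manualtheorem}[1]{\renewcommand\themanualtheoreminner{#1}\manualtheoreminner}{\endmanualtheoreminner}
\newtheorem{manualresultinner}{Result}
\newenvironment{manualresult}[1]{\renewcommand\themanualresultinner{#1}\manualresultinner}{\endmanualresultinner}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\title[Stable vacuum formation near the DLSS equation]{Stable vacuum formation in diffusive transport gradient flows\\ near the Derrida-Lebowitz-Speer-Spohn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

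\begin{document}

\begin{abstract}
We prove that smooth, strictly positive solutions can reach vacuum in finite time for a two-parameter family of unforced fourth order diffusion equations on the circle. The family consists of gradient flows of power entropies with respect to diffusive transport, and it accumulates at the DLSS equation. It contains every equation of Matthes, McCann and Savar\'e that lies strictly between the DLSS and the thin film equation. Vacuum formation is stable: it occurs for an $H^1$-open set of data, without symmetry, and we determine its rate and shape. For the Matthes-McCann-Savar\'e equations we obtain the sharp energy threshold for global positivity. The proof rests on a Liouville theorem for the linearization at a steady neck.
\end{abstract}

\maketitle

\section{Introduction and main results}
This paper is about the loss of positivity in the fourth order equations
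\begin{equation}\label{eq:main}
  \partial_t\rho=-\frac1b\,\partial_{xx}\big(\rho^a\,\partial_{xx}\rho^b\big)
\end{equation}
on the circle $\crc=\R/\mathbb Z$. For $a=1$ and $b\downarrow0$, one obtains the Derrida-Lebowitz-Speer-Spohn (DLSS) equation
\begin{equation}\label{eq:DLSS}
  \partial_t\rho=-\partial_{xx}\big(\rho\,\partial_{xx}\log\rho\big),
\end{equation}
and $(a,b)=(\frac32,\frac12)$ gives the thin film equation $\partial_t\rho=-\partial_x(\rho\,\partial_{xxx}\rho)$. We assume throughout that
\begin{equation}\label{eq:range}
  0<b<\frac12,\qquad b+\frac1{2(1-b)}<a\le1+b .
\end{equation}
Two segments in this region are of particular interest, and both end at the DLSS equation. The segment $a=1$, $0<b<1-1/\sqrt2$ consists of gradient flows in the diffusive transport distance of Matthes, Rott, Savar\'e and Schlichting \cite{MRSS}. The segment $a=1+b$, $0<b<\frac12$ is the entire interior of the family of Wasserstein gradient flows studied by Matthes, McCann and Savar\'e \cite{MMS}.

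None of these equations has a maximum principle, and a classical solution exists only as long as it stays positive. Our main result is that positivity can be lost, and that this persists under perturbation of the datum (Theorem~\ref{thm:main} is the precise version).

\begin{manualresult}{A}\label{res:A}
Assume \eqref{eq:range}. There is a non-empty set of smooth, strictly positive initial data, open in the $H^1$-topology, for which the classical solution to \eqref{eq:main} reaches vacuum at a finite time $T$ and at a single point $x_*$, with
\[
  \min_x\rho(x,t)\asymp(T-t)^{1/b}\qquad\text{and}\qquad\rho(x,T)\asymp|x-x_*|^{1/b}.
\]
Such data exist arbitrarily close to any non-negative density of finite energy that has a zero.
\end{manualresult}

The DLSS equation is a boundary point of \eqref{eq:range} and is \emph{not} covered; whether it preserves positivity remains open. Result~\ref{res:A} shows that, if it does, then this property is destroyed by an arbitrarily small change of the exponent in the entropy.

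\subsection{Fourth order diffusion --- the positivity question and known results}
Equation \eqref{eq:DLSS} was derived in \cite{DLSS} for the fluctuations of an interface in the Toom model. Bleher, Lebowitz and Speer \cite{BLS} constructed local classical solutions and raised the question whether these remain positive for all times. The later theory bypasses that question by working with non-negative weak solutions: see \cite{GST,JM} for existence, \cite{Fischer} for uniqueness, and \cite{MSS} for a contraction semigroup that admits vacuum. The same is true for the existence theory in \cite{MMS}, and for the convergence analysis of the scheme in \cite{MRSS}, whose discrete solutions are positive, but without a mesh-independent lower bound.

More is known for the thin film equations $\partial_th=-\partial_x(h^n\partial_{xxx}h)$. Positivity is preserved for $n\ge7/2$, see \cite{BF,BBDK,BBD}. For smaller $n$, numerics and matched asymptotics predict several types of rupture \cite{DGKZ,BBDK,ABB}. Rupture was proved for $0<n<\frac12$ in \cite{BBD}, and pinch-off in finite or infinite time was proved for $n=1$ under pressure boundary conditions in \cite{CENV}. Closest to our work is the recent preprint \cite{TF}, which establishes finite time rupture on the circle for $0<n<1$, for a class of even data. Those equations are not of the form \eqref{eq:main}. We know of no earlier proof of loss of positivity for any exponents in \eqref{eq:range}, and the cited results do not provide an open set of rupturing data without symmetry or boundary forcing.

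\subsection{Fourth order diffusion --- gradient structures}
Equation \eqref{eq:main} can be written as
\[
  \partial_t\rho=-\partial_{xx}\big(\rho^a\,\partial_{xx}\mathcal H_b'(\rho)\big),\qquad
  \mathcal H_b(\rho)=\int_\crc\frac{\rho^{1+b}}{b(1+b)}\dd x .
\]
For $a=1$, this is formally the gradient flow of $\mathcal H_b$ in the diffusive transport distance, which was introduced in \cite{MRSS} to describe \eqref{eq:DLSS} as the flow of the Boltzmann entropy. Power mobilities $\rho^a$ were considered in \cite{MiSS}.

For $a=1+b$, there is a second gradient structure. With $\alpha:=b+\frac12$, equation \eqref{eq:main} becomes
\begin{equation}\label{eq:MMS}
  \partial_t\rho=-\frac1\alpha\,\partial_x\Big(\rho\,\partial_x\big(\rho^{\alpha-1}\partial_{xx}\rho^\alpha\big)\Big),
\end{equation}
the Wasserstein gradient flow \cite{MMS} of the energy $\fish_\alpha(\rho)=\frac1{2\alpha^2}\int_\crc|\partial_x\rho^\alpha|^2\dd x$. Let $F_*>0$ be the infimum of $\fish_\alpha$ over the probability densities that have a zero. This elementary barrier against vacuum turns out to be optimal.

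\begin{manualresult}{B}\label{res:B}
Let $\frac12<\alpha<1$. A smooth positive probability density with energy below $F_*$ gives rise to a global, uniformly positive solution to \eqref{eq:MMS}. For every $F>F_*$, there is a non-empty $H^1$-open set of smooth positive probability densities with energy below $F$ whose solutions reach vacuum in finite time.
\end{manualresult}

Considering functions of one variable, one sees that the equations of \cite{MMS} with $\frac12<\alpha<1$ also fail to preserve positivity on tori of any dimension. We prove stability only in dimension one.

\subsection{Vacuum formation --- mechanism and method}
In the variable $\phi=\rho^b$, equation \eqref{eq:main} has steady states $\delta\,\Phi(x/\delta)$ that round off the corner $|x|$ at height $\delta$. Far from the neck, they are close to $|x|+c\delta$, and $c$ is positive because \eqref{eq:range} implies $a>3b$. A thin neck therefore looks from the outside like two overlapping fronts, and its thickness is proportional to the overlap. The fronts move with velocities that are determined by the outer profile. If they recede, the overlap is used up in finite time. This picture degenerates at both ends of the family \eqref{eq:MMS}: for $\alpha=1$ one has $c=0$, and for $\alpha=\frac12$ the steady necks grow exponentially and have no corner limit.

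The difficulty is to show that the neck remains close to a steady one until it closes. We do so by a weighted estimate for the time derivative of the pressure, uniform in the thickness of the neck. That estimate is reduced by rescaling to a Liouville theorem, in the spirit of \cite{Simon}. To prove the latter, we differentiate an ancient solution in time until it decays, as in \cite{LZ,CM}, and we use that the linearized operator is a product of two second order operators. Such factorizations are known at contact lines and at Barenblatt profiles \cite{GKO,McS}. The idea of a quasi-steady neck goes back to the formal analyses in \cite{DGKZ,BBDK,ABB}.

\section{Thin necks}

\subsection{Reformulation and notation}
Define
\[
  N:=\frac{a-b}b,\qquad \nu:=\frac{a-b-1}b,\qquad \kappa:=\frac12\min\{1,N-2\}.
\]
Since $\frac1{2(1-b)}\ge2b$ and $b^2\big(N(N-2)-\nu^2\big)=2(1-b)(a-b)-1$, condition \eqref{eq:range} implies
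\begin{equation}\label{eq:Nnu}
  N>2,\qquad\nu\le0,\qquad\nu^2<N(N-2).
\end{equation}
To a smooth positive function $\phi$, we associate the \emph{pressure} $p$ and two linear operators,
\[
  p:=\phi\phi_{xx}+\frac N2\phi_x^2,\qquad Lv:=\phi^{1-N}\big(\phi^Nv_x\big)_x=\phi v_{xx}+N\phi_xv_x,\qquad Av:=Lv+\phi_{xx}v .
\]
The operator $A$ is the linearization of $\phi\mapsto p$. Direct differentiation gives
\begin{gather}
  \big(\phi^{N+1}\phi_{xx}\big)_x=\phi^Np_x,\qquad \big(\phi^N\phi_x^2\big)_x=\frac2N\,p\,\big(\phi^N\big)_x,\label{eq:first}\\
  \phi^{N/2-1}Av=\big(\phi^{N/2}v\big)_{xx}-\frac{N-2}2\,p\,\phi^{N/2-2}v.\label{eq:conj}
\end{gather}
We further define $u:=-\phi^\nu Lp$ and $q:=Au$. Thus $p$, $u$ and $q$ are differential expressions in $\phi$ of order two, four and six. By the first identity in \eqref{eq:first}, a positive function $\rho$ solves \eqref{eq:main} if and only if $\phi=\rho^b$ solves
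\begin{equation}\label{eq:phi}
  \phi_t=u .
\end{equation}
The basic facts about classical solutions to \eqref{eq:phi} are collected in Lemma~\ref{lem:classical} in the Appendix. Along a solution, $p_t=q$, and
\begin{align}
  u_t&=-\phi^\nu(Lq+B), & B&:=up_{xx}+Nu_xp_x+\nu\phi^{-1}u\,Lp,\label{eq:u}\\
  q_t&=-A\big(\phi^\nu(Lq+B)\big)+S, & S&:=2uu_{xx}+Nu_x^2.\label{eq:q}
\end{align}
The natural length at a point $x$ is $\phi(x)$, and the natural time is $\phi(x)^{2-\nu}$. For a parameter $\theta\in(0,\frac18]$, we therefore use the local averages
\[
  [f](x):=\bigg(\frac1{|I(x)|}\int_{I(x)}f^2\bigg)^{1/2},\qquad I(x):=\big(x-\theta\phi(x),\,x+\theta\phi(x)\big).
\]
We write $2I$ for the concentric interval of twice the length. If $|\phi_x|\le1/(4\theta)$, then $\frac12\phi(x)\le\phi\le\frac32\phi(x)$ on $2I(x)$.

\subsection{The steady neck}
Let $\Phi:\R\to[1,\infty)$ be the even solution to $\Phi''=\frac N2\Phi^{-N-1}$ with $\Phi(0)=1$. Then $(\Phi')^2=1-\Phi^{-N}$ and $\Phi(y)\asymp1+|y|$. Each of the functions $\delta\,\Phi((x-\xi)/\delta)$ has constant pressure $N/2$. Differentiation with respect to $\xi$ and $\delta$ shows that, for $\phi=\Phi$, the kernel of $A$ is spanned by
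\[
  \Phi'\qquad\text{and}\qquad Z:=\Phi-y\Phi' .
\]
Clearly $\Phi'(\pm\infty)=\pm1$. Since $Z'=-y\Phi''$, the even function $Z$ decreases in $|y|$ from $Z(0)=1$ to
\begin{equation}\label{eq:cN}
  Z(\pm\infty)=c_N:=\lim_{y\to\infty}\big(\Phi(y)-y\big)=1-\int_1^\infty\Big(\big(1-\sigma^{-N}\big)^{-1/2}-1\Big)\dd\sigma>0 .
\end{equation}
Positivity holds because the integral is strictly decreasing in $N$ and equals one for $N=2$.

\subsection{Properties of nearly steady necks}
The next two lemmas do not involve time. Their constants depend only on $N$.

\begin{lemma}\label{lem:neck}
There are $\eps_0>0$ and $C$ with the following property. Let $\phi$ be smooth and positive on an interval $J$, with a critical point $\xi\in J$, and assume that
\[
  |p-N/2|\le\eps\le\eps_0\qquad\text{and}\qquad|Lp|\le K\qquad\text{on $J$}.
\]
Set $\delta:=\phi(\xi)$, $\mu:=\delta|p_x(\xi)|$ and $y:=(x-\xi)/\delta$. Then $\xi$ is the only critical point, it is a non-degenerate minimum, and on $J$,
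\begin{align}
  |\phi_x|\le2,\qquad\Big|\frac{\phi}{\delta\,\Phi(y)}-1\Big|&\le C\eps,\label{eq:shape}\\
  \big|p_x-\delta^Np_x(\xi)\,\phi^{-N}\big|&\le CK,\label{eq:px}\\
  \big|\phi_{xx}-\delta^{-1}\Phi''(y)\big|&\le C\big(K+(\eps+\mu)\,\delta^{N-1}\phi^{-N}\big).\label{eq:curv}
\end{align}
If $[\xi,\xi+\delta]\subset J$, then $\mu\le C(\eps+K\delta)$. Finally, if $e:=\eps+\mu+K|J|\le1$, then every $v\in C^2(J)$ satisfies, with $v_0:=v(\xi)$ and $v_1:=\frac2N\delta\,v_x(\xi)$,
\begin{equation}\label{eq:transfer}
  \big|v-v_0Z(y)-v_1\Phi'(y)\big|\le Ce\,\big(|v_0|+|v_1|\big)+C\|Av\|_{L^1(J)}\qquad\text{on $J$}.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:data}
There are $R_1>0$ and $C$ such that, for each $\delta\in(0,\frac12]$, there is a smooth, even and positive function $\phi_\delta$ on $[-R_1,R_1]$ with $\phi_\delta(0)=\delta$, $p(0)=N/2$, $q\equiv0$, and
\[
  |\phi_\delta'|\le2,\qquad\phi_\delta(x)\ge|x|/C,\qquad|p_x|\le C,\qquad|u(x)+Z(x/\delta)|\le C|x| .
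\]
Away from $x=0$, each derivative of $\phi_\delta$ is locally bounded, uniformly in $\delta$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:neck}}
At a critical point, $\phi\phi_{xx}=p>0$. So each critical point is a non-degenerate minimum, and there is only one. Integration of the second identity in \eqref{eq:first} from $\xi$ gives
\[
  \phi_x^2=(1+O(\eps))\big(1-\delta^N\phi^{-N}\big).
\]
By separation of variables, $\phi=\delta\,\Phi\big((1+O(\eps))y\big)$. This proves \eqref{eq:shape}, since $|y\Phi'|\le\Phi$. In particular, $\phi\asymp\delta+|x-\xi|$.

Estimate \eqref{eq:px} follows by integrating $(\phi^Np_x)_x=\phi^{N-1}Lp$ from $\xi$. A further integration over $[\xi,\xi+\delta]$ yields the bound on $\mu$. Next, \eqref{eq:first} and \eqref{eq:px} imply
\[
  \phi^{N+1}\phi_{xx}=\delta^Np(\xi)+O\big(\mu\,\delta^{N-1}\phi+K\phi^{N+1}\big).
\]
Since $\delta^{-1}\Phi''(y)=\frac N2\delta^N(\delta\Phi(y))^{-N-1}$, we obtain \eqref{eq:curv} from \eqref{eq:shape}.

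For \eqref{eq:transfer}, integrate $(\phi^Nv_x)_x=\phi^{N-1}(Av-\phi_{xx}v)$ twice:
\[
  v(x)=v(\xi)+\delta^Nv_x(\xi)\int_\xi^x\phi^{-N}+\int_\xi^xG(x,x')\,\big(Av-\phi_{xx}v\big)(x')\dd x',
\]
where $G(x,x'):=\phi(x')^{N-1}\int_{x'}^x\phi^{-N}$. Both $G$ and $\delta^{N-1}\int_\xi^x\phi^{-N}$ are bounded by $C$. The function $v_0Z(y)+v_1\Phi'(y)$ has the same Cauchy data at $\xi$ as $v$, and solves the same Volterra equation with $\delta\Phi(y)$ in place of $\phi$ and zero in place of $Av$. Under this replacement, the two bounded quantities change by $O(\eps)$, thanks to \eqref{eq:shape}, and $\phi_{xx}$ changes by $O(e)$ in $L^1(J)$, thanks to \eqref{eq:curv}. In particular, $\|\phi_{xx}\|_{L^1(J)}\le C$. Subtracting the two equations and applying Gr\"onwall's lemma proves \eqref{eq:transfer}.

\subsection{Proof of Lemma \ref{lem:data}}
Solve the system of ordinary differential equations
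\[
  \phi\phi_{xx}+\tfrac N2\phi_x^2=p,\qquad Lp=-\phi^{-\nu}u,\qquad Au=0,
\]
with $(\phi,p,u)=(\delta,N/2,-1)$ and vanishing first derivatives at $x=0$. The solution is even. Suppose that $|p-N/2|\le\eps_0$, $|u|\le2$ and $\phi\le1$ on $[-r,r]$. Then Lemma~\ref{lem:neck} applies with $K=2$ and $\mu=0$. It gives $\delta\le\phi\le\delta+2r$ and $|p_x|\le C$, so we may take $\eps=Cr$. Now \eqref{eq:transfer} yields $|u+Z(x/\delta)|\le Cr$. For $r\le R_1$ with $R_1$ small, these bounds improve the three assumptions. Hence the solution extends to $[-R_1,R_1]$, and the choice $r=|x|$ gives the stated estimates. The bounds on higher derivatives follow from the system.

\section{The linearized equation}

\subsection{Local estimate and Liouville theorem}
We need two facts about \eqref{eq:q}, regarded as a linear equation for $q$ with given $\phi$, $B$ and $S$.

\begin{lemma}\label{lem:local}
Let $I$ be a bounded interval, and assume that $\phi+\phi^{-1}+|\phi_x|+|\phi_{xx}|\le M$ on $2I\times[t_0,t_1]$. Then a smooth solution to \eqref{eq:q} satisfies
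\[
  \int_Iq(t_1)^2+c\int_{t_0}^{t_1}\!\!\int_Iq_{xx}^2\le\int_{2I}q(t_0)^2+C\int_{t_0}^{t_1}\!\!\int_{2I}\big(q^2+B^2+S^2\big),
\]
where $c,C>0$ depend only on $M$, $|I|$, $N$ and $\nu$.
\end{lemma}

\begin{proposition}[Liouville theorem]\label{prp:liouville}
Let either $\Omega=\R$ and $\phi=\Phi$ \textup{(}the neck\textup{)}, or $\Omega=(0,\infty)$ and $\phi(y)=y$ \textup{(}the cone\textup{)}. Define
\[
  \mathfrak w(y,s):=\phi(y)^{\kappa-1}+(1+|s|)^\kappa\,\phi(y)^{-1-\kappa}.
\]
Let $q$ be a distributional solution to
\begin{equation}\label{eq:lin}
  q_s=-A\big(\phi^\nu Lq\big)\qquad\text{on $\Omega\times(-\infty,0)$}
\end{equation}
with $[q]\le C\mathfrak w$. In the case of the cone, assume in addition that
\begin{equation}\label{eq:w}
  \big(\phi^\nu Lq\big)_y=-w_s\qquad\text{for a function $w$ with $|w|\le C\mathfrak w$}.
\end{equation}
Then $q=0$.
\end{proposition}

Hypothesis \eqref{eq:w} is inherited from \eqref{eq:u}. It excludes the singular solution $y^{2-N-\nu}$ at the tip of the cone, which is not always ruled out by the local bound on $q$.

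\subsection{Proof of Lemma \ref{lem:local}}
The formal adjoint of $A$ is
\[
  A^*\zeta=\phi\zeta_{xx}+(2-N)(\phi_x\zeta_x+\phi_{xx}\zeta).
\]
Let $\chi\in C_c^\infty(2I)$ with $0\le\chi\le1$ and $\chi=1$ on $I$. Then $A^*(\chi^4q)=\phi\chi^4q_{xx}+O(\chi^3|q_x|+\chi^2|q|)$. Testing \eqref{eq:q} with $\chi^4q$ and using Young's inequality, we find
\[
  \frac{\mathrm d}{\mathrm dt}\int\chi^4q^2+2c\int\chi^4q_{xx}^2\le C\int_{2I}\big(\chi^2q_x^2+q^2+B^2+S^2\big).
\]
The term with $q_x$ is absorbed by means of $\int\chi^2q_x^2=-\int\chi^2qq_{xx}-2\int\chi\chi_xqq_x$. Integration in time finishes the proof.

\subsection{Proof of Proposition \ref{prp:liouville}}
It suffices to prove the claim for mollifications of $q$ in time. We may thus assume that all time derivatives of $q$ and $w$ satisfy the hypotheses as well.

\emph{Behaviour at infinity.} Equation \eqref{eq:lin} is parabolic with smooth coefficients, so $q$ is smooth. For $|y|\ge1$, rescale a backward cylinder of size $\theta|y|\times|y|^{2-\nu}$ to unit size. The rescaled equation is uniformly parabolic with uniformly smooth coefficients, and $\mathfrak w\le C(1+|s|)|y|^{2-\nu}$ on the cylinder. The interior estimates for parabolic equations \cite{Eidelman} give
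\begin{equation}\label{eq:far}
  |\partial_s^m\partial_y^lq|\le C_{m,l}\,(1+|s|)\,|y|^{(2-\nu)(1-m)-l}\qquad\text{for $|y|\ge1$}.
\end{equation}
Likewise, each derivative of $q$ is $O(1+|s|)$ on compact subsets of $\Omega$.

\emph{Behaviour at the tip of the cone.} Let $g:=y^\nu Lq$. For $0<y\le1$, we have $g_y=O(y^{-1-\kappa})$ by \eqref{eq:w}, and so $g=O(y^{-\kappa})$. Since $(y^Nq_y)_y=y^{N-1-\nu}g$, it follows that $q_y=\beta(s)y^{-N}+O(y^{-\kappa-\nu})$. The bound $[q]=O(y^{-1-\kappa})$ forces $\beta=0$, because $1+\kappa<N-1$. Hence
\begin{equation}\label{eq:tip}
  |q|+y^\kappa|q_y|+y^\kappa|g|+y^{1+\kappa}|g_y|\le C(1+|s|)\qquad\text{for $0<y\le1$},
\end{equation}
and the same holds for all time derivatives. As $2\kappa<N-1$, all integrals below converge at $y=0$, and all boundary terms vanish there.

\emph{Energy estimate.} Let $\chi\in C_c^\infty(-2,2)$ be equal to one on $[-1,1]$. For $m\in\mathbb N$ and $R\ge1$, define
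\[
  z:=\chi(y/R)\,\partial_s^mq,\qquad f:=Lz,\qquad E(s):=\int_\Omega\phi^Nz_y^2,\qquad D(s):=\int_\Omega\phi^{N+\nu-2}f^2 .
\]
Then $z_s=-A(\phi^\nu f)+F$. The commutator $F$ is supported in $R\le|y|\le2R$, and $|F|\le C(1+|s|)R^{-(2-\nu)m}$ by \eqref{eq:far}. We have
\[
  \frac12E'=-\int_\Omega\phi^{N-1}fz_s=\int_\Omega\phi^{N-1}f\,A(\phi^\nu f)-\int_\Omega\phi^{N-1}fF .
\]
Set $h:=\phi^{(N+\nu)/2}f$. By \eqref{eq:conj} with $p=N/2$, and since $|\phi_y|\le1$,
\begin{align*}
  -\int_\Omega\phi^{N-1}f\,A(\phi^\nu f)
  &=\int_\Omega\Big(\big(\phi^{-\nu/2}h\big)_y\big(\phi^{\nu/2}h\big)_y+\frac{N(N-2)}4\frac{h^2}{\phi^2}\Big)\\
  &=\int_\Omega\Big(h_y^2+\frac{N(N-2)-\nu^2\phi_y^2}4\,\frac{h^2}{\phi^2}\Big)\ge\frac{N(N-2)-\nu^2}4\,D .
\end{align*}
The last constant is positive by \eqref{eq:Nnu}, and so $E'\le-cD+C\int_\Omega\phi^{N-\nu}F^2$. Since $\phi$ increases with $|y|$ and $z$ vanishes for $|y|\ge2R$, we have $\int_\Omega\phi^{N-\nu}z^2\le CR^{2-\nu}E$. Together with $E=-\int_\Omega\phi^{N-1}zf$ and the Cauchy-Schwarz inequality, this gives $E\le CR^{2-\nu}D$. Therefore,
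\[
  E'\le-cR^{\nu-2}E+C(1+|s|)^2R^{N+1-\nu-2(2-\nu)m}.
\]
For fixed $R$, the energy grows at most polynomially as $s\to-\infty$. Integration from $-\infty$ thus yields
\[
  E(s)\le C(1+|s|)^2R^{N+1-\nu+(2-\nu)(3-2m)} .
\]
Fix $m$ large and let $R\to\infty$. Then $\partial_s^mq$ does not depend on $y$, so it vanishes by \eqref{eq:far}. Hence $q$ is a polynomial in $s$. Since $\kappa<1$, it is independent of $s$.

\emph{Steady solutions.} Now $g=\phi^\nu Lq$ solves $Ag=0$. Both $q$ and $g$ tend to zero as $|y|\to\infty$, by the bound $[q]\le C|y|^{\kappa-1}$ and the interior estimates. On the neck, $g=\beta_0Z+\beta_1\Phi'$ has the limits $c_N\beta_0\pm\beta_1$, so $g=0$ by \eqref{eq:cN}. Then $\Phi^Nq_y$ is constant, $q$ is monotone, and so $q=0$. On the cone, $A=L$ has the kernel spanned by $1$ and $y^{1-N}$. Decay at infinity and \eqref{eq:tip} imply first $g=0$, and then $q=0$.

\section{Collapse of the neck}
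We now consider data that converge to a profile with a corner. We write $p_0^k$, $u_0^k$, $q_0^k$ for the quantities associated to $\phi_0^k$, and $p_*$, $u_*$ for those associated to $\phi_*$ on $\crc\setminus\{0\}$.

\begin{definition}\label{def:prepared}
A sequence of smooth positive functions $\phi_0^k$ on $\crc$ is \emph{well prepared with speed $V$} if:
\begin{enumerate}[(1)]
\item $\phi_0^k\to\phi_*$ uniformly, where $\phi_*$ is Lipschitz, vanishes at $0$, and is smooth and positive elsewhere;
\item $p_*$ extends continuously by $p_*(0)=N/2$, and $p_0^k\to p_*$ uniformly;
\item $|u_0^k|+|q_0^k|\le K_0$ for a constant $K_0\ge1$;
\item $u_*(r)+u_*(-r)\to-2c_NV$ as $r\downarrow0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prp:collapse}
Let $(\phi_0^k)$ be well prepared with speed $V>0$, let $\delta_k:=\min\phi_0^k$, and let $0<\eps<\frac12$. There are $R>0$ and $C'$ such that the following holds for all large $k$. The solution $\phi$ to \eqref{eq:phi} with datum $\phi_0^k$ has a maximal time of existence $T_k\le2\delta_k/V$. For $t<T_k$, its minimum $\delta(t)$ is attained at a unique point $\xi(t)\in(-R/2,R/2)$, and
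\begin{equation}\label{eq:rate}
  |\dot\delta(t)+V|\le\eps V,\qquad\lim_{t\uparrow T_k}\delta(t)=0 .
\end{equation}
Moreover, $|\phi_t|\le C'$ on $\crc$, $\phi\ge1/C'$ outside of $[-R,R]$, and on $[-R,R]$,
\begin{equation}\label{eq:profile}
  \bigg|\frac{\phi}{\delta\,\Phi\big((x-\xi)/\delta\big)}-1\bigg|\le\eps,\qquad|\phi_{xx}|\le C'\big(1+\delta^{N-1}\phi^{-N}\big).
\end{equation}
\end{proposition}

\begin{proof}
We use a continuity argument in time.
\medskip

\noindent\textbf{Step 0. A priori assumptions.}\newline
Fix $\theta:=\frac14(\|\phi_*'\|_\infty+2)^{-1}$, $\Lambda:=4K_0(1+\max\phi_*)$, and $K:=C_0K_0$, where $C_0\ge2$ depends only on $N$ and is determined in Step~3. The numbers $R,\eta\in(0,1)$ are chosen small afterwards, independently of $k$. With $\delta(t):=\min\phi(\cdot,t)$, define the weight
\[
  W:=\Lambda\,\phi^{\kappa-1}+\eta\,\delta^\kappa\phi^{-1-\kappa},
\]
and consider the inequalities
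\begin{equation}\label{eq:boot}
  |u|\le K\ \text{ on $\crc$},\qquad|p-N/2|\le\eps_0\ \text{ on $[-R,R]$},\qquad[q]\le W\ \text{ on $\crc$}.
\end{equation}
For small $R$ and large $k$, they are strict at $t=0$. Let $\tau_k$ be the supremum of all $\tau<\min\{T_k,2\delta_k/V\}$ such that \eqref{eq:boot} holds on $[0,\tau]$. Note that $\tau_k\to0$.

In Steps 1--5, the time $t$ ranges over $[0,\tau_k]\cap[0,T_k)$, and $o(1)$ denotes quantities that tend to zero as $k\to\infty$, uniformly in $t$. Constants $C$ depend only on $N$. Constants $C'$ may depend on all parameters, but not on $k$ or $t$.
\medskip

\noindent\textbf{Step 1. Convergence away from the neck.}\newline
Since $|\phi_t|\le K$, we have $\|\phi(t)-\phi_*\|_\infty=o(1)$. The periodic function $\phi^{N+1}\phi_{xx}$ has a zero, and its second derivative $-\phi^{N-1-\nu}u$ is bounded. It is thus bounded in $C^2(\crc)$. Hence $\phi(t)$ is bounded in $C^4$ on compact subsets of $\crc\setminus\{0\}$. On such sets, $q$ is bounded in $L^2$ by \eqref{eq:boot}. From $Au=q$ and $|u|\le K$, it follows that $u$ is bounded in $H^2$, and so $\phi$ is bounded in $H^6$. By interpolation,
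\begin{equation}\label{eq:outer}
  \phi(t)\to\phi_*\ \text{in $C^4$},\qquad p(t)\to p_*\ \text{and}\ u(t)\to u_*\ \text{uniformly}
\end{equation}
on compact subsets of $\crc\setminus\{0\}$, uniformly in $t$. In particular, $|u_*|\le K_0$.
\medskip

\noindent\textbf{Step 2. The pressure in the neck.}\newline
By Step 1, $\delta(t)=o(1)$, and the minimum is attained at a point $\xi(t)=o(1)$. For small $R$, we have $\phi\le1$ on $[-R,R]$, and so $|Lp|=\phi^{-\nu}|u|\le K$ there. Lemma~\ref{lem:neck} thus applies on $[-r,r]$ for each fixed $r\in(0,R]$. With \eqref{eq:outer}, it shows that $|\phi_x|\le1/(4\theta)$ on $\crc$.

By \eqref{eq:px}, $p$ differs on $[-r,r]$ by at most $CKr$ from a monotone function. Its values at $\pm r$ are controlled by \eqref{eq:outer}. With $m(r):=\max_{|x|\le r}|p_*-N/2|$, we conclude that
\begin{equation}\label{eq:pressure}
  \max_{|x|\le r}|p-N/2|\le m(r)+CKr+o(1).
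\end{equation}
For small $R$, the second inequality in \eqref{eq:boot} is therefore strict. Further, Lemma~\ref{lem:neck} gives $\mu\le C(m(r)+Kr)+o(1)$ for every $r$, and so
\begin{equation}\label{eq:mu}
  \mu=\delta|p_x(\xi)|=o(1).
\end{equation}

\noindent\textbf{Step 3. The velocity of the neck.}\newline
Cover $[-R,R]$ with bounded overlap by intervals $I(x_i)$. Since $\phi\asymp\delta+|x-\xi|$, the last inequality in \eqref{eq:boot} implies
\[
  \|q\|_{L^1(-R,R)}\le\sum\nolimits_i|I(x_i)|\,W(x_i)\le C(\Lambda R^\kappa+\eta).
\]
The number $\omega:=m(R)+KR+\Lambda R^\kappa+\eta$ can be made as small as we wish. Apply \eqref{eq:transfer} to $v=u$, with $v_0=u(\xi)$ and $v_1=\frac2N\delta u_x(\xi)$. By \eqref{eq:pressure} and \eqref{eq:mu},
\begin{equation}\label{eq:uneck}
  \big|u-v_0Z(y)-v_1\Phi'(y)\big|\le\big(C\omega+o(1)\big)\big(1+|v_0|+|v_1|\big)\qquad\text{on $[-R,R]$}.
\end{equation}
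At $x=\pm R$, we have $y\to\pm\infty$, and we obtain
\begin{equation}\label{eq:match}
  \big|u_*(\pm R)-c_Nv_0\mp v_1\big|\le\big(C\omega+o(1)\big)\big(1+|v_0|+|v_1|\big).
\end{equation}
Since $c_N>0$, it follows for small $\omega$ that $|v_0|+|v_1|\le CK_0$. Then $|u|\le CK_0$ on $\crc$, by \eqref{eq:uneck} and \eqref{eq:outer}. We take for $C_0$ twice this constant $C$, so the first inequality in \eqref{eq:boot} is strict.

The minimum is non-degenerate, and so $\dot\delta=u(\xi)=v_0$. Adding the two estimates \eqref{eq:match} and using Definition~\ref{def:prepared}(4), we find for small $R$, $\eta$ and large $k$ that
\begin{equation}\label{eq:speed}
  |\dot\delta+V|\le\eps V .
\end{equation}
Decreasing $R$ if necessary, we also obtain \eqref{eq:profile} from \eqref{eq:shape}, \eqref{eq:curv} and \eqref{eq:pressure}. From now on, $R$ and $\eta$ are fixed.
\medskip

\noindent\textbf{Step 4. Smallness of the source terms.}\newline
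Note that $1+\delta^{N-1}\phi^{-N}\le C'W$ and $\phi W\le C'$. Hence $|\phi_{xx}|\le C'W$ on $[-R,R]$. Now use
\[
  \phi^Nu_x=\delta^Nu_x(\xi)+\int_\xi^x\phi^{N-1}(q-\phi_{xx}u).
\]
The first term is $O(\delta^{N-1})$ by Step 3. The integral is bounded by $C'\phi^NW$; this follows by the covering argument from Step 3, since $\phi^{N-1}W$ is an increasing function of $\phi$. Thus, on $[-R/2,R/2]$,
\begin{equation}\label{eq:ux}
  |u_x|+\phi\,[u_{xx}]\le C'W,
\end{equation}
where the bound on $u_{xx}$ comes from $Au=q$. Further, $|p_x|+\phi|p_{xx}|\le C'(1+\mu\delta^{N-1}\phi^{-N})$ by \eqref{eq:px} and $|Lp|\le K$. Inserting these bounds into the definitions of $B$ and $S$, we obtain on $[-R/4,R/4]$ that
\begin{equation}\label{eq:source}
  \phi|B|+\phi^2[S]\le C'\big(1+\mu\,\delta^{N-1}\phi^{-N}\big)\le C'\big(\phi^{1-\kappa}+\mu\big)W .
\end{equation}

\noindent\textbf{Step 5. Rescaling.}\newline
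We show that the last inequality in \eqref{eq:boot} is strict for large $k$. Otherwise, along a subsequence, there are points $(x_k,t_k)$ with
\[
  [q](x_k,t_k)=W(x_k,t_k)=:W_k .
\]
We may assume that $r_k:=\phi(x_k,t_k)$ converges. If the limit is positive, apply Lemma~\ref{lem:local} to the interval $I(x_k)$ defined by $\phi(t_k)$, and to $[0,t_k]$. By Step 1, and since $t_k\to0$, it gives $[q]^2(x_k,t_k)\le2K_0^2+o(1)$. This is impossible, because $W_k\ge\Lambda r_k^{\kappa-1}\ge3K_0$.

Hence $r_k\to0$, and so $x_k\to0$ and $W_k\to\infty$. Introduce new variables by
\[
  x=\xi(t_k)+r_ky,\qquad t=t_k+r_k^{2-\nu}s,\qquad s_k:=-t_kr_k^{\nu-2}\le s\le0,
\]
and define
\[
  \hat\phi:=\frac\phi{r_k},\qquad\hat q:=\frac q{W_k},\qquad\hat w:=\frac{u_x}{W_k},\qquad\hat B:=\frac{r_kB}{W_k},\qquad\hat S:=\frac{r_k^{2-\nu}S}{W_k}.
\]
With the operators $\hat L$, $\hat A$ associated to $\hat\phi$, equations \eqref{eq:q} and \eqref{eq:u} give
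\begin{equation}\label{eq:rescaled}
  \hat q_s=-\hat A\big(\hat\phi^\nu(\hat L\hat q+\hat B)\big)+\hat S,\qquad\hat w_s=-\big(\hat\phi^\nu(\hat L\hat q+\hat B)\big)_y .
\end{equation}
For $s<s_k$, extend $\hat q$, $\hat B$, $\hat S$ by zero, and $\hat\phi$, $\hat w$ by their values at $s_k$. Then \eqref{eq:rescaled} holds for $s<0$ in the sense of distributions, apart from the jump of $\hat q$ at $s_k$. That jump is at most $K_0/W_k\to0$.

We may assume that $\delta(t_k)/r_k\to d\in[0,1]$. If $d>0$, let $\Omega=\R$ and $\bar\phi(y)=d\,\Phi(y/d)$. If $d=0$, assume after a reflection that $x_k>\xi(t_k)$, and let $\Omega=(0,\infty)$ and $\bar\phi(y)=y$. By \eqref{eq:shape} and \eqref{eq:pressure} with arbitrarily small $r$, we have $\hat\phi(\cdot,0)\to\bar\phi$ locally uniformly. Moreover, $|\hat\phi_s|\le Kr_k^{1-\nu}\to0$. Since $\phi_x$, $p$ and $\phi p_x$ are bounded, $\hat\phi$ is locally bounded in $C^3$. It therefore converges to $\bar\phi$ with two spatial derivatives, uniformly on compact subsets of $\Omega\times(-\infty,0]$. The rescaled points $y_k$ corresponding to $x_k$ satisfy $\hat\phi(y_k,0)=1$, and the intervals $2I(y_k)$ stay in a compact subset of $\Omega$.

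Next, $\delta(t)\le\delta(t_k)+Kr_k^2|s|$, because $\nu\le0$. By the definition of $W$, this implies
\[
  \frac W{W_k}\le C'\Big(\hat\phi^{\kappa-1}+(1+|s|)^\kappa\hat\phi^{-1-\kappa}\Big).
\]
By \eqref{eq:boot} and \eqref{eq:ux}, the same bound holds for $[\hat q]$ and $|\hat w|$. By \eqref{eq:source} and \eqref{eq:mu}, $\hat B$ and $\hat S$ tend to zero locally in $L^2$. Lemma~\ref{lem:local} now bounds $\hat q$ locally in $L^2_sH^2_y$, and \eqref{eq:rescaled} bounds $\hat q_s$ locally in $L^2_sH^{-2}_y$ for $s>s_k$. By the Aubin-Lions lemma and the local bound in $L^\infty_sL^2_y$, a subsequence of $\hat q$ converges strongly in $L^2$ on compact subsets of $\Omega\times(-\infty,0]$. We may also assume that $\hat w$ converges weakly.

The limits satisfy the hypotheses of Proposition~\ref{prp:liouville}, after a further dilation if $d>0$. Consequently, $\hat q\to0$ strongly. Apply Lemma~\ref{lem:local} on $I(y_k)$ with final time $s=0$. If $s_k\ge-1$, start at $s_k$; otherwise, average over starting times in $[-1,0]$. In both cases, $[\hat q](y_k,0)\to0$. This contradicts $[\hat q](y_k,0)=1$.
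\medskip

\noindent\textbf{Step 6. Conclusion.}\newline
For large $k$, all inequalities in \eqref{eq:boot} are strict. By continuity, $\tau_k=\min\{T_k,2\delta_k/V\}$. By \eqref{eq:speed},
\[
  0<\delta(t)\le\delta_k-(1-\eps)Vt\qquad\text{for $t<\tau_k$},
\]
and so $\tau_k=T_k<2\delta_k/V$. The function $\delta$ is decreasing, and $\phi$ remains bounded in $H^1$. If the limit of $\delta$ at $T_k$ were positive, then the solution could be continued by Lemma~\ref{lem:classical}(a). This proves \eqref{eq:rate}. The other claims are contained in \eqref{eq:boot} and Steps 1--3.
\end{proof}

\section{Stable vacuum formation: Proof of Results \ref{res:A} and \ref{res:B}}
We measure the distance between two densities by $\|\rho_1^\alpha-\rho_2^\alpha\|_{H^1(\crc)}$, where $\alpha=b+\frac12$. On strictly positive functions, this defines the usual $H^1$-topology.

\begin{manualtheorem}{A}[Stable vacuum formation]\label{thm:main}
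Assume \eqref{eq:range}. Let $\bar\rho\ge0$ with $\bar\rho^\alpha\in H^1(\crc)$ have at least one zero, and let $0<\eps<\frac12$. Then there is a non-empty, $H^1$-open subset $\mathcal U$ of the smooth positive functions on $\crc$, lying within distance $\eps$ of $\bar\rho$, with the following property. For each datum in $\mathcal U$, the classical solution to \eqref{eq:main} has a maximal time of existence $T<\eps$, and:
\begin{itemize}
\item As $t\uparrow T$, $\rho(t)$ converges uniformly to a function $\rho(T)$ with exactly one zero $x_*$. There are $\sigma_\pm\in[1-\eps,1+\eps]$ such that
\[
  \rho(x,T)=\big(\sigma_\pm|x-x_*|\big)^{1/b}\big(1+O(|x-x_*|)\big)\qquad\text{as $x\to x_*\pm0$}.
\]
\item For $t$ close to $T$, the minimum $\delta(t)^{1/b}$ of $\rho(t)$ is attained at a unique point $\xi(t)$. One has $\xi(t)\to x_*$, and $1-\eps\le\delta(t)/(T-t)\le1+\eps$.
\item For $(x,t)$ in a neighbourhood of $(x_*,T)$ with $t<T$,
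\[
  1-\eps\le\frac{\rho(x,t)^b}{\delta(t)\,\Phi\big((x-\xi(t))/\delta(t)\big)}\le1+\eps .
\]
\end{itemize}
\end{manualtheorem}

\begin{proof}
We construct a well prepared sequence, and then perturb it.
\medskip

\noindent\textbf{Step 1. Initial data.}\newline
Assume that $\bar\rho(0)=0$. Mollifying $(\bar\rho^\alpha-\lambda)_+$ for a small $\lambda>0$, we find a smooth function $U\ge0$ that vanishes near $0$ and satisfies $\|U-\bar\rho^\alpha\|_{H^1}<\eps/2$. Let $r\le R_1/2$ be so small that $U=0$ on $[-2r,2r]$. Choose $\chi\in C_c^\infty(-2r,2r)$ with $0\le\chi\le1$, $\chi=1$ on $[-r,r]$, and $|\chi'|\le2/r$. With the functions from Lemma~\ref{lem:data} and a sequence $\delta_k\downarrow0$, define
\[
  U_k:=U+\chi\,\phi_{\delta_k}^{\alpha/b}+(1-\chi)\,r^{\alpha/b},\qquad\phi_0^k:=U_k^{b/\alpha}.
\]
For $\delta_k\le r$, we have $\|U_k-U\|_{H^1}\le Cr^{\alpha/b-1/2}$. Fix $r$ such that this is less than $\eps/2$.

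Along a subsequence, $\phi_0^k$ and $p_0^k$ converge uniformly on $\crc$, and smoothly away from $0$. The functions $u_0^k$ and $q_0^k$ are uniformly bounded, and $u_*(x)=-c_N+O(|x|)$ by Lemma~\ref{lem:data} and \eqref{eq:cN}. Hence the sequence is well prepared with speed $V=1$.
\medskip

\noindent\textbf{Step 2. Stability.}\newline
Let $\mathcal B_k$ be a $C^6$-open neighbourhood of $\phi_0^k$ in the smooth positive functions, so small that $\phi$, $p$, $u$ and $q$ vary in it by less than $1/k$ in the supremum norm. Any sequence with $k$th term in $\mathcal B_k$ is well prepared with speed one. Therefore, for all large $k$, \emph{every} datum in $\mathcal B_k$ satisfies the conclusion of Proposition~\ref{prp:collapse}, for some $R$ and $C'$, and has a time of existence below $\eps/2$. Indeed, a sequence of exceptions would contradict that proposition.

Fix such a $k$. Let $\mathcal U$ be the set of smooth positive data, at distance less than $\eps$ from $\bar\rho$, whose solution satisfies $\rho(t_0)^b\in\mathcal B_k$ at some time $t_0\in(0,\eps/2)$. This set contains $(\phi_0^k)^{1/b}$, and it is open by Lemma~\ref{lem:classical}(b).
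\medskip

\noindent\textbf{Step 3. Asymptotics.}\newline
For a datum in $\mathcal U$, apply the conclusion of Proposition~\ref{prp:collapse} from time $t_0$ on. Then $T<\eps$, and the rate and the profile follow from \eqref{eq:rate} and \eqref{eq:profile}. Since $\phi_t$ is bounded, $\phi(t)$ has a uniform limit $\phi(T)$. If $x_*$ is a limit point of $\xi(t)$, then \eqref{eq:profile} gives
\[
  (1-\eps)|x-x_*|\le\phi(x,T)\le(1+\eps)|x-x_*|\qquad\text{on $[-R,R]$}.
\]
So $x_*$ is the only zero, and $\xi(t)\to x_*$. By the second estimate in \eqref{eq:profile}, $\phi(T)$ has a bounded second derivative on each side of $x_*$. This yields the expansion of $\rho(T)$.
\end{proof}

\begin{proof}[Proof of Result \ref{res:B}]
Along a positive solution to \eqref{eq:MMS}, the mass is conserved and $\fish_\alpha$ is non-increasing. Hence $\rho^\alpha$ is bounded in $H^1$. Suppose that the initial energy is below $F_*$. If $\min\rho(t_j)\to0$ for a sequence of times, then a weak limit of $\rho(t_j)^\alpha$ defines a probability density with a zero and with energy below $F_*$, which is impossible. So $\rho$ is uniformly positive, and it is global by Lemma~\ref{lem:classical}(a).

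Given $F>F_*$, choose a probability density $\bar\rho$ with a zero and with $\fish_\alpha(\bar\rho)<F$, and apply Theorem~\ref{thm:main} with a small $\eps$. The equation is invariant under $\rho(x,t)\mapsto\lambda\rho(x,\lambda^{2b}t)$. Normalizing the data in $\mathcal U$ to unit mass thus gives the desired open set.
\end{proof}

\appendix

\section{Classical solutions}

\begin{lemma}\label{lem:classical}
Let $\phi_0$ be smooth and positive on $\crc$.
\begin{enumerate}[(a)]
\item Equation \eqref{eq:phi} has a unique smooth positive solution with datum $\phi_0$ on a maximal interval $[0,T)$. If $T<\infty$, then $\|\phi(t)\|_{H^1}+\|1/\phi(t)\|_\infty$ is unbounded.
\item Let $0<t<T$, and let $\phi_0^j$ be smooth positive data with $\phi_0^j\to\phi_0$ in $H^1$. Then their solutions exist up to time $t$ for large $j$, and $\phi^j(t)\to\phi(t)$ in $C^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
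The equation is quasilinear and parabolic: $\phi_t+\phi^{2+\nu}\phi_{xxxx}$ is a sum of powers of $\phi$ times products of at least two derivatives, of total order four. By standard theory \cite{Eidelman,Lunardi}, it has a unique local smooth solution, which can be continued as long as $1/\phi$ and all derivatives of $\phi$ remain bounded.

Write $\|\cdot\|$ for the $L^2$-norm, and assume that $\phi$ and $1/\phi$ are bounded. For $m\ge1$, integration by parts shows that $\frac12\frac{\mathrm d}{\mathrm dt}\|\partial_x^m\phi\|^2+\int\phi^{2+\nu}(\partial_x^{m+2}\phi)^2$ is a sum of integrals of products of $l\ge3$ derivatives of $\phi$, with bounded coefficients. Each derivative has order at most $m+2$, and the total order is $2m+4$. The Gagliardo-Nirenberg inequalities bound such an integral by a power of $\|\phi_x\|$ times $\|\partial_x^{m+2}\phi\|$ to the power $(2m+3-l/2)/(m+1)<2$. Hence
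\begin{equation}\label{eq:Hm}
  \frac{\mathrm d}{\mathrm dt}\|\partial_x^m\phi\|^2+c\,\|\partial_x^{m+2}\phi\|^2\le C\big(1+\|\phi_x\|\big)^{C}.
\end{equation}
This proves (a). For $m=1$, it shows that an $H^1$-bound persists for a definite time. For $m\ge2$, we have $\|\partial_x^m\phi\|^{m+1}\le\|\phi_x\|^2\|\partial_x^{m+2}\phi\|^{m-1}$, so the damping in \eqref{eq:Hm} is superlinear. At positive times, all derivatives are thus bounded in terms of the bounds on $\|\phi\|_{H^1}$ and $1/\phi$ alone.

For (b), let $z:=\phi^j-\phi$, and let $\rho^j$, $\rho$ be the corresponding densities. As long as $\frac12\phi\le\phi^j\le2\phi$, the relative entropy
\[
  H:=\int_\crc\Big(\frac{(\rho^j)^{1+b}-\rho^{1+b}}{1+b}-\phi\,(\rho^j-\rho)\Big)\dd x
\]
is comparable to $\|z\|^2$, and
\[
  H'=-\frac1b\int_\crc z_{xx}\Big((\rho^j)^az_{xx}+\big((\rho^j)^a-\rho^a\big)\phi_{xx}\Big)+\int_\crc\big(z\rho_t-\phi_t(\rho^j-\rho)\big)\le C\|z\|^2 .
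\]
Here we used Young's inequality for the first integral, and Taylor's formula for the second. So $z\to0$ in $L^2$. On a short interval $[0,t_1]$, on which the $H^1$-bound persists, this implies $z\to0$ uniformly. The assumption $\frac12\phi\le\phi^j\le2\phi$ is therefore preserved, and the smoothing estimates give convergence in $C^\infty$ on $(0,t_1]$. Since $t_1$ depends only on the bounds for $\phi$ on $[0,t]$, finitely many repetitions prove (b).
\end{proof}

\end{document}
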